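\documentclass[12pt, leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{convention}[lemma]{Convention}
\newtheorem{algorithm}[lemma]{Algorithm}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cI}{\mathcal{I}}

\title[Levels of approaching pseudolines]{Levels of approaching pseudolines and row selection in Monge matrices via pencils}
\author{Claude}
\date{Autonomous unpublished manuscript}
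\keywords{$k$-level, halving lines, approaching pseudolines, Monge matrices, row selection, reduced words}
\subjclass[2020]{52C30, 52C45, 68U05}

\begin{document}

\begin{abstract}
We study levels in arrangements of approaching pseudolines, that is, of graphs of functions whose pairwise differences are monotone. We prove that the $r$-th level of $n$ such curves has $O(nr^{\eps})$ vertices for every $\eps>0$. This bound was recently announced for straight lines, and it is false for general pseudolines. As an application, the medians of all rows of an arbitrary real $n\times n$ Monge matrix can be found in time $O(n^{1+\eps})$.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\mathcal{A}$ be a simple arrangement of $n$ lines or pseudolines. An \emph{$r$-vertex} of $\mathcal{A}$ is a crossing with exactly $r-1$ curves below it. If $\mathcal{A}$ is encoded by a commutation class of reduced words of the longest permutation, then the number of $r$-vertices is the multiplicity of one simple reflection (see \cite{GGJNP}). Bounding this number is the $k$-set problem of Lov\'asz \cite{Lov} and Erd\H{o}s--Lov\'asz--Simmons--Straus \cite{ELSS}. For a long time the best bounds were the same for lines and pseudolines: $O(n^{4/3})$ from above \cite{Dey,TT} and $ne^{\Omega(\sqrt{\log n})}$ from below \cite{Toth}.

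The two cases were separated in 2026. More precisely, (1) a power saving for lines was obtained in \cite{OAI}, (2) Gu \cite{Gu} announced the bound $n^{1+o(1)}$ for lines, and (3) Holmsen--Lee \cite{HL} constructed pseudolines with $\Omega(n^{\log 26/\log 13})$ halving crossings. We know \cite{Gu} only through the account in \cite{HL}, according to which (1) and (2) rely on the geometry of straight lines.

On the other hand, there is a classical family of arrangements between these two. Pseudolines are \emph{approaching} if the difference of any two of them is monotone. They form $2^{\Theta(n^2)}$ combinatorial types, against $2^{\Theta(n\log n)}$ for lines \cite{FPS}. Their discrete form is a \emph{Monge matrix}, whose columns play the role of the curves. Here the $k$-set problem becomes the \emph{row selection problem}, which asks for the $r$-th smallest entry of every row. It was studied for the larger class of totally monotone matrices by Kravets--Park \cite{KP} and by Agarwal--Sen \cite{AS}, who solved it in time $O(n^{3/2}\log n)$ for square matrices. To our knowledge, no exponent below the pseudoline exponent $4/3$ was known for levels of approaching pseudolines or for row medians of Monge matrices.

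The goal of this paper is to show that the exponent is $1$ for both problems. For every $\eps>0$, we prove the following:
\begin{enumerate}
\item[{\rm (i)}] Any $n$ approaching pseudolines have $O(nr^{\eps})$ $r$-vertices (Theorem \ref{thm: level}).
\item[{\rm (ii)}] The $r$-th smallest entries of all rows of a real $m\times n$ Monge matrix can be found in time $O(m+n^{1+\eps}\log m)$, using only comparisons of entries (Theorem \ref{thm: selection}).
\end{enumerate}
Statement (i) contains the bound for lines, and our proof does not use \cite{OAI,Gu}.

\medskip

We first attach an exponent $\theta$ to the cost of cutting a level by vertical lines (Definition \ref{def: theta}). If $\theta>0$, a nearly extremal example has two features: its curves return to the level at most scales, and it is filled with \emph{pencils} of pairwise crossing curves (Proposition \ref{prop: model}). This part holds for all pseudolines and uses the convex chains of \cite{AACS,Dey}.

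Secondly, we study the \emph{shear} of a set of curves over a time interval. Although its size is arbitrary, pencils and returning curves allow us to compare the shears of different boxes (Proposition \ref{prop: strips}). A martingale argument then shows that the distribution of heights in a typical box is almost invariant under a translation, so that it grows linearly (Theorem \ref{thm: saturation}). Extracting a regular counterexample from an extremal exponent, and deducing uniformity from almost invariance, are ideas familiar from the work of Hochman \cite{Hoc} and Orponen \cite{Orp} in fractal geometry. Boxes of slopes, times and heights appear in \cite{CPZ}. We need no result from these papers.

In the last part, we show that linear growth is incompatible with the existence of pencils (Section \ref{sec: vanishing}) and deduce (i) and (ii) (Section \ref{sec: applications}). All logarithms are to base $2$.

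\section{Monge families and their chains}

\begin{definition}
A \emph{Monge family} consists of continuous functions $f_q:\R\to\R$, indexed by a finite totally ordered set, such that
\begin{enumerate}
\item[{\rm (a)}] $f_{q'}-f_q$ is strictly increasing whenever $q<q'$,
\item[{\rm (b)}] no three graphs have a common point.
\end{enumerate}
We call $q$ a \emph{curve} and the variable $t$ \emph{time}.
\end{definition}

Fix $r$ and call the $r$-vertices simply \emph{vertices}. Let $\Gamma(t)$ be the mean of the $r$-th and the $(r+1)$-st smallest values $f_q(t)$. A curve meets $\Gamma$ exactly at its vertices and changes side at each of them. An \emph{edge} is an arc of a curve between two consecutive vertices on it. Joining the arcs above $\Gamma$ at common vertices gives the \emph{upper chains}, and joining those below $\Gamma$ gives the \emph{lower chains}. At a vertex on $q<q'$, the upper chain passes from $q$ to $q'$ and the lower chain passes from $q'$ to $q$.

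\begin{definition}
For a set $E$ of vertices, put
\[ s(E)=2|E|-\#\{\text{edges with both ends in }E\}. \]
A \emph{run} of $E$ is a maximal set of consecutive vertices of a chain that belong to $E$.
\end{definition}

Each vertex lies on two chains and each edge on one. Hence $s(E)$ is the number of runs, and $s$ is subadditive. The same count can be made along curves. Thus the vertices of $E$ lie on at most $s(E)$ curves, with equality if $E$ consists of all vertices over an interval.

A \emph{window} is a compact time interval whose endpoints are not crossing times.

\begin{lemma}\label{lem: chains}
Let $W=[t_-,t_+]$ be a window and put $x(q)=f_q(t_-)$, $y(q)=f_q(t_+)$.
\begin{enumerate}
\item[{\rm (1)}] Along the curves through consecutive vertices of a chain in $W$, the values $x$ and $y$ are strictly monotone in opposite directions.
\item[{\rm (2)}] Let $U,U'$ be arcs of two upper chains, or of two lower chains, over a common subinterval of $W$. Suppose that all curves of $U$ have smaller $x$ than all curves of $U'$. Then there are no two disjoint intervals each containing a vertex of $U$ and a vertex of $U'$. The same holds with $y$ in place of $x$.
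\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $q<q'$ cross in $W$, then $x(q)>x(q')$ and $y(q)<y(q')$.

(2) If a curve of $U'$ meets a curve of $U$, their difference is positive at $t_-$ and hence strictly decreasing. So $U'-U$ passes from positive to negative at each of its zeros. Thus $U'(t)\le U(t)$ implies $U'<U$ at all later times. Now $U'-U$ is nonpositive at the vertices of one arc and nonnegative at those of the other, since both arcs lie on the same side of $\Gamma$. This gives the assertion for $x$. For $y$, reverse time.
\end{proof}

\begin{definition}\label{def: theta}
Let $\Phi(N)$ be the supremum of $\sum_W s(E\cap W)/s(E)$ over all Monge families, all $r$, all nonempty sets $E$ of vertices and all partitions of time into at most $N$ intervals $W$. We put
\[ \theta=\lim_{N\to\infty}\frac{\log\Phi(N)}{\log N}. \]
\end{definition}

Note that $\Phi$ is nondecreasing, $1\le\Phi(N)\le N$ and $\Phi(NN')\le\Phi(N)\Phi(N')$. Hence the limit exists, $0\le\theta\le1$, and $\Phi(N)\ge N^\theta$ for all $N$.

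\begin{theorem}\label{thm: theta}
We have $\theta=0$.
\end{theorem}

\emph{From now until the end of Section \ref{sec: vanishing}, we assume that $\theta>0$.}

\section{Pencils in a nearly extremal family}

\subsection{Incidences}
An \emph{incidence} is a pair $\om=(q,t)$, where $t$ is the time of a vertex on $q$.

\begin{lemma}\label{lem: extremal}
For arbitrarily large $K$, there are a set $E$ of vertices of a Monge family, $2^K$ consecutive windows, called leaves, and a set $\Omega$ of incidences at vertices of $E$ in the leaves such that
\begin{enumerate}
\item[{\rm (a)}] all leaves contain the same number of incidences, and those in one leaf lie on distinct curves,
\item[{\rm (b)}] $|\Omega|\ge 2^{\theta K-o(K)}s(E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $N$ large and a partition with $\sum_W s(E\cap W)\ge N^\theta s(E)/2$. Let $n_1\ge n_2\ge\cdots$ be the numbers of curves through the vertices of the sets $E\cap W$. Counting along curves gives $\sum_W s(E\cap W)\le s(E)+\sum_j n_j$. Hence $jn_j\ge N^\theta s(E)/(4+4\log N)$ for some $j$. Put $K=\lfloor\log j\rfloor$. In each of the $2^K$ intervals with the largest counts, choose $n_j$ incidences on distinct curves, and enlarge these intervals to consecutive windows. Since $n_j\le s(E)$, we have $\log N=O(K)$, and (b) follows.
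\end{proof}

Let $\mu$ be the uniform probability measure on $\Omega$. We identify a set of times, or of curves, with the set of its incidences. Group the leaves dyadically, and let $J_i(\om)$ be the window of \emph{depth} $i$ containing $\om$, so that $\mu(J_i)=2^{-i}$. Two incidences on the same curve are \emph{twins}. Let $d_i(\om)$ be the number of twins of $\om$ in $J_i(\om)$, including $\om$. An index $i$ is a \emph{drop} of the sequence $d$ if $\lfloor\log d_i\rfloor>\lfloor\log d_{i+1}\rfloor$.

We often use the following observation. If a set of positive measure is divided into at most $B$ parts, then a random point lies in a part of relative measure at most $1/R$ with probability at most $B/R$. For example,
\begin{equation}\label{eq: tail}
\mathbb{E}\,\big(\log (d_i/d_{i+M})-M\big)_+\le 2 .
\end{equation}

\subsection{Pencils}

\begin{definition}
Let $N=2^M$ and $p=\lfloor N^{\theta/4}\rfloor$. An \emph{$N$-pencil} in a window $W$ is a set of $p$ incidences in $W$, on curves $q_1<\cdots<q_p$, such that
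\begin{enumerate}
\item[{\rm (a)}] the curves $q_a$ pairwise cross in $W$,
\item[{\rm (b)}] for each $a<p$, the incidences in $W$ whose curve lies strictly between $q_a$ and $q_{a+1}$ and crosses all of $q_1,\dots,q_p$ in $W$ have measure at least $N^{-8}\mu(W)$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem: cheap}
Let $N=2^M$ be large and let $W$ be a window of depth $j\le K-M$. Suppose that $S\subset\Omega\cap W$ contains no $N$-pencil in $W$. Then there is $S_0\subset S$ with $\mu(S\setminus S_0)\le 11\mu(W)/N$ and with the following property. For every set $R$ of vertices in $W$, there are sets $R_{W'}\subset R\cap W'$, indexed by the subwindows $W'$ of depth $j+M$, such that
\begin{enumerate}
\item[{\rm (a)}] their union contains every vertex of $R$ belonging to an incidence of $S_0$,
\item[{\rm (b)}] $\sum_{W'}s(R_{W'})\le N^{\theta/2}s(R)$.
\end{enumerate}
\end{lemma}

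\begin{proof}
Order the curves by $x$, as in Lemma \ref{lem: chains}. Divide them into at most $3N^3$ intervals, called \emph{columns}, each of which is a single curve or has measure at most $N^{-3}\mu(W)$ in $W$. Define \emph{rows} in the same way from $y$. A \emph{tile} is the intersection of a row and a column.

Call a column \emph{special} if some chain has consecutive vertices in $W$, each on a curve of the column, that meet at least four subwindows. This chain then follows curves of the column throughout two subwindows in which it has vertices. By Lemma \ref{lem: chains} (2), the column is determined by these two subwindows and the type of the chain. So there are at most $N^2$ special columns, and none of them is a single curve. The same holds for rows. Let $S_0$ be obtained from $S$ by deleting the special rows and columns, and the tiles in which $S$ has measure less than $N^{-8}\mu(W)$.

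Order the tiles by the product order. Curves in incomparable tiles cross in $W$. An antichain of $2p$ tiles meeting $S_0$ would give an $N$-pencil, by choosing an incidence from every second tile. By Dilworth's theorem, the tiles meeting $S_0$ are therefore covered by $2p$ monotone lattice paths. Consider the maximal straight segments $\tau$ of these paths that meet $S_0$. Each lies in a row or a column which is not special. Let $R[\tau]$ be the set of vertices of $R$ on curves of $\tau$, and put $R_{W'}=\bigcup_\tau R[\tau]\cap W'$. Then (a) holds.

By Lemma \ref{lem: chains} (1), the tiles of one path that are visited by a given run of $R$ lie in a single row or column. So the run meets at most $6p$ of the sets $R[\tau]$. It meets each of them in consecutive vertices, which lie in at most three subwindows. Hence $\sum s(R_{W'})\le18p\,s(R)$, which gives (b).
\end{proof}

\begin{proposition}\label{prop: pencils}
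Let $\delta>0$, let $N=2^M$ be large in terms of $\delta$, and let $K$ be large in terms of $N$. For each window $W$, let $S(W)\subset\Omega\cap W$ contain no $N$-pencil in $W$. Then $\om\in S(J_j(\om))$ with probability at most $\delta$, where $\om$ and $j\in\{0,\dots,K\}$ are uniformly random.
\end{proposition}

\begin{proof}
Write $\Phi(N)=N^{\theta+\gamma}$, where $\gamma\to0$ as $N\to\infty$. Fix a residue class modulo $M$ and consider the depths $j\le K-M$ in it. For a set $\pi$ of such depths, let $\Omega_\pi$ consist of the $\om$ with $\om\in S_0(J_j(\om))$ for all $j\in\pi$.

Starting from $E$, we cover the vertices of $\Omega_\pi$ by one set in each window, descending $M$ depths at a time. We use Lemma \ref{lem: cheap} at the depths in $\pi$, and simply intersect with the subwindows at the other depths. In a leaf, $s$ of the covering set bounds the number of incidences of $\Omega_\pi$, by Lemma \ref{lem: extremal} (a). Thus
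\[ |\Omega_\pi|\le N^2\, 2^{(\theta+\gamma)K}N^{-\theta|\pi|/2}s(E),\qquad\text{so}\qquad \mu(\Omega_\pi)\le2^{\gamma K-\theta M|\pi|/2+o(K)}. \]
There are at most $2^{K/M}$ sets $\pi$. The union of the $\Omega_\pi$ with $|\pi|\ge\delta K/(2M)$ therefore has measure $o(1)$ if $\gamma+1/M<\theta\delta/4$. It remains to average over the residue classes and add the error $11/N$.
\end{proof}

\subsection{The model}
We fix $\eps_0=\theta/40$.

\begin{proposition}\label{prop: model}
There is $M_0$ with the following property. For every large $L$, there is a finite set $\Omega$ of incidences with uniform measure $\mu$, dyadically nested windows $J_i$ of measure $2^{-i}$ $(0\le i\le L)$, and a subset $\Omega_0$ with $\mu(\Omega_0)\ge\theta/5$ such that
\begin{enumerate}
\item[{\rm (1)}] $d_0(\om)/d_L(\om)\ge2^{\theta L/2}$ for $\om\in\Omega_0$,
\item[{\rm (2)}] for $\om\in\Omega_0$, all but $\eps_0L$ of the indices $i\le L$ are within $M_0$ of a drop of $d(\om)$,
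\item[{\rm (3)}] $\Omega_0$ is a disjoint union of $N$-pencils in windows of depth $L$, where $N=2^{\lfloor\eps_0L\rfloor}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Use the examples of Lemma \ref{lem: extremal}, with $j$ uniformly random in $\{L,\dots,K\}$ and $K\to\infty$. By Jensen's inequality, $\mathbb{E}\log d_0\ge\log(|\Omega|/s(E))\ge\theta K-o(K)$, while $d_K=1$. Telescoping gives $\mathbb{E}\log(d_{j-L}/d_j)\ge\theta L-o(1)$. By \eqref{eq: tail}, we have $d_{j-L}/d_j\ge2^{\theta L/2}$ with probability at least $\theta/3$. In that case there is a drop in $[j-L,j)$.

Pass to a subsequence along which, for every $M$, the probability that $j$ is within $M$ of a drop has a limit $\varphi(M)$. The function $\varphi$ is nondecreasing and bounded. Choose $M_0$ with $\varphi(M)-\varphi(M_0)\le\eps_0\theta/100$ for all $M$. Consider the indices in $[j-L,j]$ that are within $L$, but not within $M_0$, of a drop. By Markov's inequality, their number exceeds $\eps_0L/2$ with probability at most $\theta/25$.

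So (1) and (2) hold for the range $[j-L,j]$ with probability at least $\theta/4$. In each window of depth $j$, remove disjoint $N$-pencils from the set of such $\om$ as long as possible. By Proposition \ref{prop: pencils}, what is left has probability at most $\theta/20$. Hence, for some $j$ and some window of depth $j-L$, the removed pencils have relative measure at least $\theta/5$. Restrict to this window and renumber the depths.
\end{proof}

\section{Boxes and their shears}

From now on we work in the model of Proposition \ref{prop: model} and ignore the curves without incidences.

\subsection{Boxes}
For an interval $I$ of curves and a time interval $J=[t_1,t_2]$, the \emph{shear} is
\[ \si(I\times J)=(f_{\max I}-f_{\min I})(t_2)-(f_{\max I}-f_{\min I})(t_1). \]
It is monotone and superadditive in each of $I$ and $J$. For $q,q'\in I$, the function $f_{q'}-f_q$ varies by at most $\si(I\times J)$ on $J$.

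Put $\xi(q)=\mu\{q'<q\}+\mu\{q\}/2\in(0,1)$. A \emph{class} of depth $k$ is the set of curves with $\xi$ in a given dyadic interval of length $2^{-k}$. For $\om=(q,t)$, let $I_k(\om)$ be the class containing $q$. We call $I_k\times J_i$ a \emph{box} and put
\begin{align*}
\si_\om(k,i)&=\si(I_k(\om)\times J_i(\om)),\\
B_\om(k,i,\rho)&=\{(q',t')\in I_k(\om)\times J_i(\om)\ |\ |f_{q'}(t)-f_q(t)|\le\rho\},\\
G_\om(k,i)&=\mu\big(B_\om(k,i,\si_\om(k,i))\big).
\end{align*}
We usually omit $\om$. Both $\si(k,i)$ and $G(k,i)$ are nonincreasing in $k$ and in $i$.

For $\om\in\Omega_0$, the members of its pencil are its \emph{companions}. Let $e_k(\om)$ be the number of companions in $I_k(\om)$, including $\om$. By the definition of a pencil, $e_0=p$, $e_{2L}=1$ and
\begin{equation}\label{eq: bottom}
G(k,i)\ge N^{-8}2^{-L}\ge2^{-2L}\qquad\text{whenever }e_k\ge2.
\end{equation}

Choose $\om\in\Omega$, $0\le k<2L$ and $0\le i\le L$ independently and uniformly. Let $\cR$ be the event that $\om\in\Omega_0$ and $k$ is a drop of $e(\om)$. Then
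\begin{equation}\label{eq: c}
\mathbb{P}(\cR)\ge c>0,\quad\text{with $c$ independent of $L$}.
\end{equation}
Indeed, the numbers $\lfloor\log e_k\rfloor-\lfloor\log e_{k+1}\rfloor$ sum to $\lfloor\log p\rfloor\ge\theta\eps_0L/5$. Also $e_k/e_{k+1}>2^x$ has probability at most $2^{1-x}$ on $\Omega_0$. So the terms above a suitable constant contribute at most half of the sum in expectation.

\begin{convention}
The triple $(\om,k,i)$ is \emph{rich} if $\cR$ holds and $i$ is within $M_0$ of a drop of $d(\om)$. We say that a property involving constants holds \emph{almost always} if, for every tolerance $\delta>0$, the constants can be chosen independently of $L$ so that
\[ \mathbb{P}(\text{the triple is rich and the property fails})\le\delta\qquad\text{for all large }L. \]
Triples for which a shifted index such as $k-C$ or $i+C$ is out of range have probability $o(1)$ and are counted as failures.
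\end{convention}

\begin{lemma}\label{lem: branching}
Fix integers $a,b$ and $R\ge1$, and write $k'=k+a$, $i'=i+b$. For large $C$, the following hold almost always.
\begin{enumerate}
\item[{\rm (1)}] The ratios $e_{k'-C}/e_{k'}$, $e_{k'}/e_{k'+C}$, $d_{i'-C}/d_{i'}$ and $d_{i'}/d_{i'+C}$ are at least $R$.
\item[{\rm (2)}] Increasing either index of $\si(k',i')$ by $C$ divides it by at least $R$, and decreasing either index by $C$ multiplies it by at least $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If one of the ratios is less than $R$, its range contains at most $\log R+1$ drops. Then $k$, or $i$, is at bounded distance from a drop which is followed, or preceded, by only $O(1)$ drops within distance $C/2$. Any interval of length $C/2$ contains $O(1)$ such drops. So the probability of failure is $O(1/C)+o(1)$.

(2) By superadditivity, fewer than $R$ subclasses of a class carry more than a fraction $1/R$ of its shear over a given window. Condition on the pencil of $\om$ and on the larger class. This determines the window, and $\om$ is uniform among the companions in that class. By (1), with a larger $R$, it almost always avoids these subclasses. For the second index, condition on the curve of $\om$ and the larger window, and use twins.
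\end{proof}

The same reasoning will be used repeatedly:
\begin{equation}\label{eq: avoid}
\parbox{0.86\textwidth}{Suppose that boundedly many windows of depth $i+b+C$ are specified in terms of $k$, $i$, the curve of $\om$ and $J_{i+b}(\om)$. If $C$ is large, then $\om$ almost always avoids them. The same holds for classes of depth $k+a+C$ specified in terms of $k$, $i$, the pencil of $\om$ and $I_{k+a}(\om)$.}
\end{equation}

\begin{lemma}\label{lem: extremes}
Let $A=A(k,i)\subset\Omega$ contain $\om$ almost always. There is $C$, depending only on the tolerance and not on $A$, such that almost always $\om$ has
\begin{enumerate}
\item[{\rm (1)}] companions in $A\cap I_{k-C}$ on both sides of $I_k$, and twins in $A\cap J_{i-C}$ on both sides of $J_i$,
\item[{\rm (2)}] companions in $A\cap I_k$ on both sides of $I_{k+C}$, and twins in $A\cap J_i$ in two different windows of depth $i+C$ to the right of $J_{i+C}$.
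\end{enumerate}
\end{lemma}

\begin{proof}
If $\om\in A$ lacks the required companions, then it lies in the first or the last subclass that contains a member of its pencil belonging to $A$. These are two specified subclasses, and Lemma \ref{lem: branching} (1) applies as in \eqref{eq: avoid}. Twins are treated in the same way.
\end{proof}

\subsection{Regular incidences}

\begin{definition}
For $C\ge4$, an incidence is \emph{$(C,\Lambda)$-regular} at $(k,i)$ if
\[ \mu\big(B(k-C,\,i-C,\,C\si(k-C,i-C))\big)\le\Lambda\,G(k+C,i+C). \]
\end{definition}

\begin{lemma}\label{lem: regular}
For each $C$, the incidence $\om$ is almost always $(C,\Lambda)$-regular for large $\Lambda$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem: branching}, there is $C'\ge C$ such that almost always the left side is at most $G(k-C',i-C')$. Also $e_{k+C'}\ge2$ almost always. For fixed $\om\in\Omega_0$, sum
\[ \log G(k-C',i-C')-\log G(k+C',i+C') \]
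over the pairs $(k,i)$ with $e_{k+C'}\ge2$. By \eqref{eq: bottom}, this telescopes to at most $4C'L$ on each of the $O(L)$ diagonals. The terms are nonnegative and their mean is $O(C')$, so Markov's inequality applies.
\end{proof}

\begin{lemma}\label{lem: clusters}
Let $0\le a\le C$. Let $I^\circ\times J^\circ$ be a box of depth $(k+a,i+a)$ with shear $\si^\circ$, and let $\hat I\times\hat J$ be the box of depth $(k-C,i-C)$ containing it. Let $F\subset I^\circ\times J^\circ$ consist of $(C,\Lambda)$-regular incidences whose curves all meet one curve $q_0\in\hat I$ over $\hat J$. Then the values of these curves at any time $t^\circ\in J^\circ$ are covered by at most $\Lambda$ intervals of length $8\si^\circ$.
\end{lemma}

\begin{proof}
Take a maximal subset of $F$ whose values at $t^\circ$ differ pairwise by more than $4\si^\circ$. For each member, consider the set $B$ that defines $G(k+C,i+C)$. Its curves stay within $2\si^\circ$ of the curve of that member on $J^\circ$, so these sets are disjoint. All curves of $F$ stay within $\hat\si=\si(\hat I\times\hat J)$ of $q_0$ on $\hat J$. Hence all these sets lie in $B_{\om'}(k-C,i-C,4\hat\si)$ for every member $\om'$. Regularity of the member with the smallest $G(k+C,i+C)$ shows that there are at most $\Lambda$ members.
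\end{proof}

\subsection{Thin strips}
The following proposition bounds the shear of a long thin strip by that of a small box. It takes the place of the product formula for the shear of straight lines.

\begin{proposition}\label{prop: strips}
For each $a\ge0$, there are $b\ge a$, $C$ and $\Lambda$ such that almost always $\om$ is $(C,\Lambda)$-regular and
\begin{enumerate}
\item[{\rm (H)}] $\si_\om(k,i+b)\le20\,\si_\om(k+a,i+a)$,
\item[{\rm (V)}] $\si_\om(k+b,i)\le20\,\si_{\om^\circ}(k+a,i+a)$ for every $(C,\Lambda)$-regular twin $\om^\circ\in J_i(\om)$, including $\om$ itself.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $C\ge\max(a,4)$ by Lemma \ref{lem: extremes} (1), and then $\Lambda$ by Lemma \ref{lem: regular}. We choose $b$ last.

(H) Let $\om_0$ be an incidence on $q_0$ and put $J^\circ=J_{i+a}(\om_0)$. Let $I^\circ\not\ni q_0$ be one of the at most $2^{a+C}$ classes of depth $k+a$ in $I_{k-C}(\om_0)$, and put $\si^\circ=\si(I^\circ\times J^\circ)$. The function $\psi=f_{q_0}-f_{\min I^\circ}$ is strictly monotone. Consider the times in $J^\circ$ at which $q_0$ crosses the curve of a regular incidence of $I^\circ\times J^\circ$. By Lemma \ref{lem: clusters}, the values of $\psi$ at these times lie in at most $\Lambda$ intervals of length $10\si^\circ$. There are at most $4\Lambda$ windows of depth $i+b$ on which $\psi$ attains an endpoint of one of these intervals. Let $A$ be the set of $\om_0$ that avoid these windows for every $I^\circ$. By \eqref{eq: avoid}, $\om\in A$ almost always if $b$ is large.

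Thus $\om$ is almost always regular and has companions $\om_0\in A\cap I_{k-C}$ on both sides of $I_k$. Take $I^\circ=I_{k+a}(\om)$. The curve of each such $\om_0$ crosses that of $\om$ in $J_{i+b}(\om)=J_{i+b}(\om_0)$. So $\psi$ varies by at most $10\si^\circ$ on this window. Adding the estimates for the two sides gives (H).

(V) Let $\om\in\Omega_0$ and put $I^\circ=I_{k+a}(\om)$. Let $J^\circ$ be one of the $2^{a+C}$ windows of depth $i+a$ in $J_{i-C}(\om)$. Denote its left endpoint by $t^\circ$ and put $\si^\circ=\si(I^\circ\times J^\circ)$. Consider the curves of the pencil of $\om$ that lie in $I^\circ$ and carry a regular incidence in $J^\circ$. By Lemma \ref{lem: clusters}, their values at $t^\circ$ lie in at most $\Lambda$ intervals of length $8\si^\circ$. For each interval, mark the first and the last of these curves with value in it. Let $A$ be the set of $\om\in\Omega_0$ such that $I_{k+b}(\om)$ contains no marked curve for any $J^\circ$. By \eqref{eq: avoid}, $\om\in A$ almost always if $b$ is large.

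Suppose that $\om\in A$ and that its curve carries a regular incidence in $J^\circ$. Then there are marked curves on both sides of $I_{k+b}(\om)$ whose values at $t^\circ$ differ by at most $8\si^\circ$. They cross at a time $t'\in J_L(\om)$. Hence the shear of $I_{k+b}(\om)$ between $t^\circ$ and $t'$ is at most $8\si^\circ$.

Now $\om$ almost always has twins in $A\cap J_{i-C}$ on both sides of $J_i$. Apply the last estimate to both of them, with $J^\circ=J_{i+a}(\om^\circ)$. The two time intervals cover $J_i$, and (V) follows.
\end{proof}

\section{Linear growth of the height distribution}

This section is devoted to the following theorem.

\begin{theorem}\label{thm: saturation}
For every tolerance $\delta>0$, there is $\lambda_1$ with the following property. For every $H$ and all large $L$, the probability that $(\om,k,i)$ is rich and
\[ \mu\big(B(k,i,\rho\,\si(k,i))\big)<\frac{\rho}{\lambda_1}\,G(k,i)\qquad\text{for some }1\le\rho\le H \]
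is at most $\delta$.
\end{theorem}

It is essential that $\lambda_1$ does not depend on $H$.

\subsection{Two filtrations}
Consider a box $I\times J$ of depth $(k,i)$ with shear $\si$. Let $q_*=\min I$ and $t_*=\min J$. For $(q',t')$ in the box, put
\[ u=f_{q'}(t_*)-f_{q_*}(t_*),\qquad z=f_{q'}(t')-f_{q_*}(t'). \]
Then
\begin{equation}\label{eq: z-u}
z-u=\si([q_*,q']\times[t_*,t'])\in[0,\si].
\end{equation}

Fix $H'\ge1$. Let $\ell$ be the least power of $2$ with $\ell\ge H'\si$. Translate the dyadic grid of $\R$ by one random amount, uniform modulo a power of $2$ exceeding all these lengths. Define the \emph{cells}
\begin{itemize}
\item $\cL_{k,i}(\om)$: the incidences in the box of $\om$ for which $f_{q'}(t_*)$ lies in the same grid interval of length $\ell$ as for $\om$,
\item $\cP_{k,i}(\om)$: the incidences in the box of $\om$ for which $z$ lies in the same grid interval of length $\ell$ as for $\om$.
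\end{itemize}
If $\si=0$, the grid intervals are taken to be points. For fixed $i$, the partitions $\cL_{k,i}$ get finer as $k$ grows. For fixed $k$, the partitions $\cP_{k,i}$ get finer as $i$ grows.

\begin{lemma}\label{lem: independence}
Fix $C$ and $\eta>0$, and write $\cL=\cL_{k,i}(\om)$, $\cP=\cP_{k,i}(\om)$. With probability tending to $1$ as $L\to\infty$, the following hold.
\begin{enumerate}
\item[{\rm (1)}] If $Y\subset\cL$ is a union of cells of $\cL_{k+C,i}$ and $J'$ is a window of depth $i+C$, then $|\mu(Y\cap J')-\mu(J'\,|\,\cL)\mu(Y)|\le\eta\mu(\cL)$.
\item[{\rm (2)}] If $Y\subset\cP$ is a union of cells of $\cP_{k,i+C}$ and $I'$ is a union of classes of depth $k+C$, then $|\mu(Y\cap I')-\mu(I'\,|\,\cP)\mu(Y)|\le\eta\mu(\cP)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $i$, $J_i$ and the grid. The conditional distribution $v_k$ of $J_{i+C}(\om)$ given $\cL_{k,i}(\om)$ is a martingale in $k$, with values in the simplex of $\R^{2^C}$. By orthogonality of increments, $\sum_k\mathbb{E}\|v_{k+C}-v_k\|_2^2\le C$. Hence the mean of $\|v_{k+C}-v_k\|_1$ over $\om$ and $k$ tends to $0$. By Markov's inequality, its conditional mean on $\cL$ is at most $\eta$ with probability tending to $1$. This implies (1). For (2), exchange the roles of $k$ and $i$.
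\end{proof}

\subsection{Proof of Theorem \ref{thm: saturation}}
We may assume that $H\ge40$. Write $I\times J$ for the box of $\om=(q,t)$, and write $\si$, $u_0$ for its shear and the value of $u$ at $\om$.

\medskip
\noindent\textbf{The first step: the constants.}
We choose the constants in the following order, each time with a small tolerance.
\begin{enumerate}
\item[{\rm (a)}] Choose $H'$ so that almost always the grid intervals defining $\cL$ and $\cP$, expressed in $u$ and $z$, both contain $[u_0-2H\si,u_0+2H\si]$. The probability of failure is $O(H/H')$.
\item[{\rm (b)}] Choose $C_0$ by Lemma \ref{lem: extremes} (2). Then choose $C_1,C_2,C_3$ by Proposition \ref{prop: strips}, applied with $(a,b)=(C_0,C_1)$, $(C_1,C_2)$, $(C_2,C_3)$.
\item[{\rm (c)}] By Lemma \ref{lem: branching} (2), choose $C\ge C_3$ so that almost always
\[ \si(k+C,i)\le\frac{\si(k+C_3,i)}{10^7H'},\qquad \si(k,i+C)\le\frac{\si(k,i+C_2)}{10^7H'}. \]
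\item[{\rm (d)}] Put $g=G(k+C,i+C)$. Both $\cL$ and $\cP$ lie in $B(k,i,3H'\si)$. By Lemma \ref{lem: regular}, choose $\Lambda$ so that almost always $\mu(\cL),\mu(\cP)\le\Lambda g$.
\item[{\rm (e)}] Choose $\kappa>0$ so that almost always $\mu(J_{i+C}(\om)\,|\,\cL)\ge\kappa$ and $\mu(I_{k+C}(\om)\,|\,\cP)\ge\kappa$. The probability of failure is at most $2^{C+1}\kappa$.
\item[{\rm (f)}] Apply Lemma \ref{lem: independence} with $\eta=\kappa^2/(16\Lambda)$.
\end{enumerate}
Let $\cI$ be the union of the classes of depth $k+C$ in $I$ whose shear over $J$ is at most $\si/(2H')$. By (c), $q\in\cI$. We also require
\begin{equation}\label{eq: density}
\mu\{\cI\times J,\ |u-u_0|\le2\si\}\ge\lambda_0^{-1}\mu\{I\times J,\ |u-u_0|\le2\si\}\ge G(k,i)/\lambda_0.
\end{equation}
The second inequality always holds. To check the first, divide the $u$-axis into intervals of length $2\si$. The interval $|u-u_0|\le2\si$ contains the one of $\om$ and is contained in that interval together with its two neighbours. So the probability that $q\in\cI$ and \eqref{eq: density} fails is at most $3/\lambda_0$. Note that $\lambda_0$ depends only on $\delta$.

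Let $A$ be the set of incidences having all these properties, including the regularity and the inequalities in (b).

\medskip
\noindent\textbf{The second step: a rectangle with thin sides.}
By Lemma \ref{lem: extremes} (2), almost always $\om\in A$ and there are
\begin{itemize}
\item companions $\om_1,\om_2\in A\cap I$, on curves $q_1<I_{k+C_0}(\om)<q_2$,
\item twins $\om^\circ,\om'\in A\cap J$, such that $J_{i+C_0}(\om)$, $J_{i+C_0}(\om^\circ)$, $J_{i+C_0}(\om')$ are distinct and in increasing order.
\end{itemize}
Let $t_1=t$, let $t_2$ be the time of $\om'$, and put
\[ S=\si([q_1,q_2]\times[t_1,t_2])\in(0,\si]. \]
This rectangle contains the box of depth $(k+C_0,i+C_0)$ of $\om^\circ$. Applying (V) to $\om$, then (H) to $\om$ and $\om'$, and then (V) to $\om_1$ and $\om_2$, we obtain
\begin{gather*}
\si_\om(k+C_1,i)\le20S,\qquad \si_\om(k,i+C_2),\ \si_{\om'}(k,i+C_2)\le400S,\\
\si_{\om_a}(k+C_3,i)\le20\,\si_{\om_a}(k+C_2,i+C_2)\le20\,\si_\om(k,i+C_2)\le8000S.
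\end{gather*}
Put $I^a=I_{k+C}(\om_a)$, $J^1=J_{i+C}(\om)$ and $J^2=J_{i+C}(\om')$. By (c),
\begin{equation}\label{eq: thin}
\si(I^a\times J),\ \si(I\times J^b)\le S/(1000H')\qquad(a,b\in\{1,2\}).
\end{equation}
The values of $u$ at $\om_1,\om_2,\om'$ are within $\si$ of $u_0$. So these incidences lie in $\cL$ and $\cP$, by (a) and \eqref{eq: z-u}. By (e), the numbers $\alpha_b=\mu(J^b\,|\,\cL)$ and $\beta_a=\mu(I^a\,|\,\cP)$ are at least $\kappa$.

\medskip
\noindent\textbf{The third step: almost invariance.}
Define measures on $\R$ by
\[ U_a(D)=\beta_a^{-1}\mu\{I^a\times J,\ u\in D\},\qquad Z_b(D)=\alpha_b^{-1}\mu\{I\times J^b,\ z\in D\}. \]
Put $s_{ab}=\si([q_*,q_a]\times[t_*,t_b])$. By \eqref{eq: thin}, $z-u$ is within $S/500$ of $s_{ab}$ on $I^a\times J^b$. Moreover, $u$ varies by at most $S/500$ on each cell of $\cL_{k+C,i}$ in $I^a$, and $z$ varies by at most $S/500$ on each cell of $\cP_{k,i+C}$ in $J^b$.

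Let $D$ be an interval. All intervals below lie in the range of (a). We write $D^+$ for the enlargement of $D$ by $S/20$ on each side. Apply Lemma \ref{lem: independence} (1) to the cells in $I^a$ that meet $\{u\in D\}$. Next pass from $u$ to $z$ on $I^a\times J^b$, and apply Lemma \ref{lem: independence} (2) to the cells in $J^b$ that meet the resulting set. This gives
\[ \alpha_b\beta_aU_a(D)\le\alpha_b\beta_aZ_b(D^++s_{ab})+2\eta\Lambda g. \]
The same argument works in the opposite direction. By the choice of $\eta$,
\begin{equation}\label{eq: transfer}
U_a(D)\le Z_b(D^++s_{ab})+g/8,\qquad Z_b(D)\le U_a(D^+-s_{ab})+g/8.
\end{equation}
We now pass from $Z_1$ to $U_2$, $Z_2$, $U_1$ and back to $Z_1$. Since $s_{22}-s_{21}-s_{12}+s_{11}=S$, we get
\begin{equation}\label{eq: shift}
Z_1([y,y'])\le Z_1([y+4S/5,\ y'+6S/5])+g/2
\end{equation}
for $u_0-7\si\le y\le y'\le u_0+H\si$.

\medskip
\noindent\textbf{The last step: linear growth.}
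Let $w$ be the largest $Z_1$-measure of a closed interval of length $S/2$ in $[u_0-7\si,u_0+7\si]$. On the set defining $g$, the value of $z$ differs from its value at $\om$ by at most $2\si(I\times J^1)$. Hence $w\ge g$. Take for $y$ the left endpoint of an interval attaining $w$, and cancel the common part of the two intervals in \eqref{eq: shift}. We find
\[ Z_1((y',y'+6S/5])\ge w/2\qquad\text{for }u_0+8\si\le y'\le u_0+H\si. \]
Therefore, for $40\le\rho\le H$,
\[ Z_1([u_0,u_0+(\rho-4)\si])\ge\frac{\rho\si w}{4S},\qquad Z_1([u_0-5\si,u_0+5\si])\le\frac{21\si w}{S}. \]
Define $U$ like $U_a$, with $\cI$ in place of $I^a$. Here $\mu(\cI\,|\,\cP)\ge\kappa$, since $q\in\cI$. The proof of \eqref{eq: transfer} applies to $U$ and $Z_1$, with no translation and with an enlargement by $3\si$. Thus
\[ U\{|u-u_0|\le(\rho-1)\si\}\ge\frac{\rho\si w}{5S},\qquad U\{|u-u_0|\le2\si\}\le\frac{22\si w}{S}. \]
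The incidences of $I\times J$ with $|u-u_0|\le(\rho-1)\si$ lie in $B(k,i,\rho\si)$. By \eqref{eq: density}, we conclude that $\mu(B(k,i,\rho\si))\ge\rho\,G(k,i)/(110\lambda_0)$. This is trivially true for $1\le\rho\le40$ as well, so we may take $\lambda_1=110\lambda_0$. \qed

\section{Vanishing of the exponent}\label{sec: vanishing}

Write $G_i=G(k,i)$ and $m_i=\mu(I_k\times J_i)$, and put
\[ \gamma_i=\log\frac{G_i}{m_id_i}. \]
We show that $\gamma_i$ can hardly increase with $i$, whereas the pencils force it to increase.

\begin{lemma}\label{lem: step}
For every tolerance $\delta>0$, there is $\lambda_2$ such that the following holds for every large $M$ and all $L$ large in terms of $M$. The probability that $(\om,k,i)$ is rich and $\gamma_{i-M}-\gamma_i<-\log\lambda_2$ is at most $\delta$.
\end{lemma}

\begin{proof}
Let $\lambda$ be large in terms of $\delta$ only. Put $\si=\si(k,i)$ and
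\[ \rho=\max\big(2,\ m_{i-M}/(\lambda m_i)\big). \]
Both numbers depend only on the box. Except with probability $1/\lambda$, we have $\rho\le2^M$. The shears of $I_k$ over the subwindows of $J_{i-M}$ sum to $\si(k,i-M)$. Hence $\si/\si(k,i-M)\le\lambda m_i/m_{i-M}$, except with probability $1/\lambda$. Together with Lemma \ref{lem: branching} (2), this shows that almost always
\[ \rho\si\le\si(k,i-M). \]

Divide the $u$-axis of the box into intervals of length $\rho\si/2$. Let $Y$ be the set of curves of $I_k$ with $u$ in the same interval as the curve $q$ of $\om$. These curves are within $\rho\si$ of $q$ at the time of $\om$, so
\[ G_{i-M}\ge\mu(Y\times J_{i-M}). \]
Except with probability $1/\lambda$,
\[ \frac{\mu(Y\times J_{i-M})}{\mu(Y\times J_i)}\ge\frac1\lambda\cdot\frac{\mu(q\times J_{i-M})}{\mu(q\times J_i)}=\frac{d_{i-M}}{\lambda d_i}, \]
as one sees by summing $\mu(q\times J_i)$ over the curves $q\in Y$ that violate it. The set $B(k,i,\rho\si)$ is covered by the interval of $Y$ and three further intervals on each side. Thus, except with probability $7/\lambda$,
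\[ \mu(Y\times J_i)\ge\mu(B(k,i,\rho\si))/\lambda. \]
Theorem \ref{thm: saturation} with $H=2^M$ now gives
\[ G_{i-M}\ge\frac{d_{i-M}}{d_i}\cdot\frac{m_{i-M}}{m_i}\cdot\frac{G_i}{\lambda^3\lambda_1}. \qedhere \]
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm: theta}}]
Apply Lemma \ref{lem: step} with $\delta=\eps_0c$, where $c$ is as in \eqref{eq: c}. We estimate the mean $\Delta$ of $\gamma_{i-M}-\gamma_i$ over $M\le i\le L$, conditionally on $\cR$, as $L\to\infty$.

By Proposition \ref{prop: model} (2), the bound of Lemma \ref{lem: step} fails with conditional probability at most $2\eps_0+o(1)$. In all cases $G_{i-M}\ge G_i$, so
\[ \gamma_{i-M}-\gamma_i\ge-\log(m_{i-M}/m_i)-\log(d_{i-M}/d_i). \]
The estimate \eqref{eq: tail} holds for $m$ as well as for $d$. Hence
\begin{equation}\label{eq: lower}
\Delta\ge-\log\lambda_2-4\eps_0M-4/c-o(1).
\end{equation}

On the other hand, $\sum_{i=M}^L(\gamma_{i-M}-\gamma_i)=\sum_{a=0}^{M-1}(\gamma_a-\gamma_{L-a})$. On $\cR$ we have $e_k\ge2$. By \eqref{eq: bottom}, $G_{L-a}/m_{L-a}\ge N^{-8}2^{-M}$, while $G_a/m_a\le1$. Therefore
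\[ \gamma_a-\gamma_{L-a}\le8\eps_0L+M-\log(d_M/d_{L-M}). \]
By Proposition \ref{prop: model} (1) and \eqref{eq: tail}, the conditional mean of $\log(d_M/d_{L-M})$ is at least $20\eps_0L-O(M/c)$. So $\Delta\le-12\eps_0M+o(1)$. Since $\lambda_2$ and $c$ do not depend on $M$, this contradicts \eqref{eq: lower} for large $M$. Thus $\theta=0$.
\end{proof}

\section{Levels and row selection}\label{sec: applications}

\subsection{Levels}

\begin{theorem}\label{thm: level}
For every $\eps>0$, there is $C_\eps$ such that a Monge family of $n$ curves has at most $C_\eps\,nr^{\eps}$ $r$-vertices, for each $1\le r<n$.
\end{theorem}

\begin{proof}
Let $E$ be a nonempty set of vertices, and cut time into $|E|$ intervals with one vertex of $E$ in each. Then $2|E|\le\Phi(|E|)s(E)$. By Theorem \ref{thm: theta}, $|E|=O(s(E)^{1+\eps})$.

Divide the sequence of all vertices greedily into consecutive groups, each involving at most $7r$ curves. Every group has $O(r^{1+\eps})$ vertices, and every group except the last involves at least $6r$ curves. A curve that is among the lowest $r+1$ at two times is among the lowest $2r+1$ in between, since any curve below it in between is below it at one of the two times. So at most $3r$ curves of a group occur in earlier groups. Hence there are $O(n/r)$ groups.
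\end{proof}

\begin{remark}
For large $n$, it follows that the commutation classes constructed in \cite{HL} cannot be drawn with approaching pseudolines. Our argument gives no explicit $C_\eps$, and it does not determine the exponent for general pseudolines.
\end{remark}

\subsection{Monge matrices}
A real $m\times n$ matrix $(a_{tq})$ is \emph{Monge} if $a_{tq'}-a_{tq}$ is nonincreasing in $t$ whenever $q<q'$. After reversing the columns, we may assume that these differences are nondecreasing. Ties in a row are broken by the column index. Let $A_t$ be the set of columns containing the $r$ smallest entries of row $t$.

\begin{theorem}\label{thm: selection}
For every $\eps>0$ and every Monge matrix with $m\ge2$ rows, the following hold.
\begin{enumerate}
\item[{\rm (1)}] $X:=\sum_t|A_t\setminus A_{t+1}|=O(nr^\eps)$.
\item[{\rm (2)}] Given constant-time access to the entries, the $r$-th smallest entries of all rows can be found deterministically in time $O(m+n^{1+\eps}\log m)$, using only comparisons within rows.
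\end{enumerate}
\end{theorem}

For (2), we use the kinetic tournament of Basch--Guibas--Hershberger \cite{BGH}.

\begin{algorithm}\label{alg: selection}
Fix a balanced binary tree on the columns, in their order, and maintain a set $A$, initially $A_1$. Each node stores its \emph{winner}, which is the column of $A$ below it with the largest entry in the current row. It also stores the first later row in which the comparison of the winners of its children is reversed. This row is found by binary search. A second tree does the same for the smallest entries outside $A$. On passing to the next row, do the following.
\begin{enumerate}
\item[{\rm (A1)}] Update, from the bottom up, the nodes scheduled for this row and their ancestors.
\item[{\rm (A2)}] While the largest entry in $A$ exceeds the smallest entry outside $A$, exchange the two columns and update their ancestors.
\item[{\rm (A3)}] Report the largest entry in $A$.
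\end{enumerate}
\end{algorithm}

\begin{proof}[{\bf Proof of Theorem \ref{thm: selection}}]
(1) Add $\eta q+\eta^2tq$ to $a_{tq}$, with $\eta>0$ small. This implements the tie-breaking and makes the differences strictly increasing. Interpolate each column linearly, extend it linearly beyond the first and last rows, and perturb the entries slightly to remove triple points. We obtain a Monge family. Its set of $r$ lowest curves changes only at $r$-vertices, by one exchange at each. So Theorem \ref{thm: level} applies.

(2) Each exchange in (A2) removes a column outside the new set $A_t$ and inserts a column of it. So the algorithm is correct and makes $X$ exchanges in total. While $A$ is unchanged below a node, the difference between the winning entries of its right and left subtrees is monotone in $t$. Hence the winning side changes at most once during such a period, and there are $O((n+X)\log n)$ changes of side as the rows advance. Every node updated in (A1) is an ancestor of, or equal to, a scheduled node with no scheduled descendant, and such a node changes side. Thus there are $O((n+X)\log^2n)$ updates, each costing $O(\log m)$. Keeping the scheduled nodes in one list for each row costs $O(m)$ more. The assertion follows from (1).
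\end{proof}

\end{document}
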